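\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}
\newcommand{\Li}{\operatorname{Li}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\LL}{\mathbb L}
\newcommand{\mm}{\mathfrak m}
\newcommand{\uu}{\mathfrak u}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{MACHIN-TYPE FORMULAS FOR $\zeta(k)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every $k\ge2$ there is a formula
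$\zeta(k)=\sum_i\gamma_i\Li_k(x_i)$ with finitely many rational
coefficients $\gamma_i$ and arbitrarily small positive rational
arguments $x_i$. For any $\theta>1/3$, the numerator of each $x_i$ can be
kept below the $\theta$-th power of its denominator. The same holds for
every value $\Li_k(r)$ at a rational $r\in[-1,1]$, and for every product
$\pi^{2l}\log r_1\cdots\log r_{k-2l}$ with positive rational $r_j$.
\end{abstract}

\section{Introduction}

Write $\Li_k(x)=\sum_{n\ge1}x^n/n^k$. The identity
\begin{equation}\label{eq:pi2}
\pi^2=36\Li_2(\tfrac12)-36\Li_2(\tfrac14)-12\Li_2(\tfrac18)
+6\Li_2(\tfrac1{64})
\end{equation}
allowed Bailey, Borwein and Plouffe \cite{BBP} to compute isolated binary
digits of $\pi^2$. Like Machin's formula
$\pi/4=4\arctan\frac15-\arctan\frac1{239}$, it replaces a slowly
convergent series by a few geometrically convergent ones of the same
shape.

Behind \eqref{eq:pi2} lies a multiplicative relation among the numbers
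$1-x$, namely
\begin{equation}\label{eq:mult}
\tfrac12\cdot\tfrac{63}{64}=(\tfrac34)^2\cdot\tfrac78 .
\end{equation}
The same relation gives something in weight $3$, but there an unwanted
term appears \cite{BBP}:
\begin{equation}\label{eq:z3}
\tfrac{35}2\zeta(3)-\pi^2\log2=36\Li_3(\tfrac12)-18\Li_3(\tfrac14)
-4\Li_3(\tfrac18)+\Li_3(\tfrac1{64}).
\end{equation}
The question we settle is whether, in every weight $k$, there is a formula
\begin{equation}\label{eq:machin}
\zeta(k)=\sum_{i}\gamma_i\Li_k(x_i),\qquad
\gamma_i,x_i\in\Q,\quad |x_i|<1,
\end{equation}
with finitely many terms and nothing else on the right-hand side. We call
\eqref{eq:machin} a \emph{Machin-type formula}.

Low weights can be attacked with functional equations such as Kummer's
\cite{Lewin}. Broadhurst \cite{Broadhurst} went further by also admitting
certain Gaussian rational arguments. His results on $\zeta(k)$ include
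the following:

\begin{center}
\begin{tabular}{c|l|l}
$k$ & additional terms & status in \cite{Broadhurst}\\ \hline
$3,4,5$ & none & proved\\
$7,9,11$ & products of powers of $\pi$ and $\log2$ & numerical
\end{tabular}
\end{center}

\noindent
His construction stops at $k=11$. For general $k$ there are geometrically
convergent expressions involving multiple polylogarithms and products
\cite[Sec.~7]{BBBL}, but these are not of the form \eqref{eq:machin}.

The closest earlier result is due to Zagier \cite{ZagierA,ZagierB}. By a
theorem of Erd\H os, Stewart and Tijdeman \cite{EST}, the equation
$x+x'=1$ can have very many solutions composed of few primes. Zagier
deduced that in every weight there are nontrivial combinations of
(modified) polylogarithms at rational points whose value lies in
$\Q\,\zeta(k)$. This count of dimensions does not show that the rational
factor is ever different from $0$ when the points $\pm1$ are left out.

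We show that it can be made different from $0$, for the ordinary
polylogarithm and with arguments as small as one likes. Thus
\eqref{eq:machin} exists for all $k$. The precise statement is
Theorem~\ref{T1} in Section~\ref{sec:general}.

\section{Recognizing the formulas}\label{sec:rec}

Fix $k\ge2$. Let $V=\Q_{>0}^\times\otimes\Q$, written additively, and let
$v(r)\in V$ be the class of a positive rational $r$. The $v(p)$, $p$
prime, form a basis of $V$. To a finite formal sum
$\xi=\sum_x\gamma_x[x]$ of rationals $0<x<1$ we attach
\begin{align}
E_1(\xi)&=\sum_x\gamma_x\,v(1-x)\otimes v(x)^{k-1},\label{eq:E1}\\
E_w(\xi)&=\sum_x\gamma_x\Li_w(x)\,v(x)^{k-w},\qquad 2\le w\le k.
\label{eq:Ew}
\end{align}
These lie in $\R\otimes V\otimes\Sym^{k-1}V$ and $\R\otimes\Sym^{k-w}V$,
respectively. The last one, $E_k(\xi)=\sum\gamma_x\Li_k(x)$, is the number
we care about. If the $\gamma_x$ are rational, the criterion is
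\begin{equation}\label{eq:crit}
E_1(\xi)=\dots=E_{k-1}(\xi)=0\quad\Longrightarrow\quad
E_k(\xi)\in\Q\,\zeta(k).
\end{equation}
This is a version of Zagier's inductive criterion \cite{ZagierA}, which
was established for the single-valued polylogarithms by Beilinson and
Deligne \cite{BD} and by de Jeu \cite{deJeu}. We derive the version we
need from the theory of motivic periods.

Let $\cH=\bigoplus_{w\ge0}\cH_w$ be the graded $\Q$-algebra of effective
motivic periods of mixed Tate motives over $\Q$ (see \cite{DG},
\cite{BrownN} and \cite[Sec.~3]{BrownI}). It comes with a period
homomorphism $\per:\cH\to\mathbb C$, a homomorphism $A\mapsto A^\uu$ to the
Hopf algebra $\cA$ of unipotent periods, and a multiplicative coaction
$\Delta:\cH\to\cH\otimes\cA$. Put
$\Delta'A=\Delta A-A\otimes1-1\otimes A^\uu$. We use three known facts.

\begin{enumerate}
\item[(a)] There is $\LL\in\cH_1$ with $\per\LL=2\pi\sqrt{-1}$,
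$\LL^\uu=0$ and $\Delta\LL=\LL\otimes1$. There is a linear map
$V\to\cH_1$, $v(r)\mapsto\log^\mm r$, with $\per\log^\mm r=\log r$ and
$\Delta'\log^\mm r=0$. We write $\log^\uu r=(\log^\mm r)^\uu$.

\item[(b)] For rational $0<x\le1$ and $w\ge2$ there is
$\Li_w^\mm(x)\in\cH_w$ with period $\Li_w(x)$, and
\[
\Delta'\Li^\mm_w(x)=\sum_{j=1}^{w-1}\Li^\mm_{w-j}(x)\otimes
\frac{(\log^\uu x)^j}{j!}.
\]
Here $\Li_1^\mm(x)=-\log^\mm(1-x)$ for $x<1$, and $\Li_1^\mm(1)=0$. This is
a special case of Goncharov's formula for the coproduct of iterated
integrals (\cite{Goncharov}; for the coaction see \cite{BrownZ,BrownN}).

\item[(c)] For $w\ge2$, the kernel of $\Delta'$ on $\cH_w$ is spanned by
$\LL^w$ and $\zeta^\mm(w)=\Li_w^\mm(1)$, and these two are proportional if
$w$ is even. This expresses Borel's theorem \cite{Borel} that
$K_{2w-1}(\Q)$ has rank $1$ for odd $w\ge3$ and rank $0$ for even $w$;
see \cite{DG}.
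\end{enumerate}

Call $A=(r;A_1,\dots,A_k)$ a \emph{chain} if $r$ is a positive rational,
the $A_w\in\cH_w$ have real periods, $A_1$ lies in the image of $V$, and
\begin{equation}\label{eq:chain}
\Delta'A_w=\sum_{j=1}^{w-1}A_{w-j}\otimes\frac{(\log^\uu r)^j}{j!},
\qquad 2\le w\le k.
\end{equation}
By (b), each rational $0<x\le1$ gives a chain
$(x;\Li_1^\mm(x),\dots,\Li_k^\mm(x))$, which we identify with $[x]$. By (a)
and the binomial theorem, each $r$ and each $l$ with $0\le2l\le k$ give a
chain with
\begin{equation}\label{eq:logchain}
A_w=\LL^{2l}\,\frac{(\log^\mm r)^{w-2l}}{(w-2l)!}\quad(w\ge2l),
\qquad A_w=0\quad(w<2l).
\end{equation}
Set $T_w(A)=A_w\otimes v(r)^{k-w}\in\cH_w\otimes\Sym^{k-w}V$, and extend
$T_w$ to formal $\Q$-linear combinations of chains. On combinations of the
$[x]$ with $x<1$, the map $T_1$ is $-E_1$ followed by the injection
$V\to\cH_1$ in the first factor, and $(\per\otimes\mathrm{id})T_w=E_w$ for
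$w\ge2$.

\begin{lemma}\label{L1}
Let $2\le w\le k$, and let $\xi$ be a $\Q$-linear combination of chains
with $T_1(\xi)=\dots=T_{w-1}(\xi)=0$. Then
$T_w(\xi)\in\zeta^\mm(w)\otimes\Sym^{k-w}V$.
\end{lemma}

\begin{proof}
For $1\le j<w$ there is a linear map
$\Sym^{k-w+j}V\to\cA\otimes\Sym^{k-w}V$ that sends $v(r)^{k-w+j}$ to
$(\log^\uu r)^j\otimes v(r)^{k-w}$ for all $r$. By \eqref{eq:chain},
$(\Delta'\otimes\mathrm{id})T_w(\xi)$ is therefore a sum of linear images of
the $T_{w-j}(\xi)$, and so it vanishes. Now apply (c). For odd $w$ the
element $\LL^w$ cannot occur, because its period is imaginary while that
of $T_w(\xi)$ is real.
\end{proof}

Since $\zeta(w)\neq0$, in the situation of the lemma $T_w(\xi)$ vanishes as
soon as its period does. Induction on $w$ gives \eqref{eq:crit}.

\section{The case of arbitrary $k$}\label{sec:general}

Fix real numbers $\frac13<\theta<1$ and $M\ge1$, and let
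\[
\cX=\{a/b:\ a,b\text{ coprime positive integers},\ a<b^\theta,\ b>M\}.
\]
Every element of $\cX$ is smaller than $M^{\theta-1}$. We regard
\begin{equation}\label{eq:system}
E_1(\xi)=\dots=E_{k-1}(\xi)=0,\qquad E_k(\xi)=\zeta(k)
\end{equation}
as a system of linear equations for the coefficients $\gamma_x$,
$x\in\cX$. Solutions of the first $k-1$ equations are not enough. We must
also know that the last equation is independent of them. In the next
section we prove that there is no linear dependence at all among the
equations. This leads to our main result.

\begin{theorem}\label{T1}
Let $k\ge2$, $\frac13<\theta<1$ and $M\ge1$. Then there is a finite formula
\[
\zeta(k)=\sum_{x\in\cX}\gamma_x\Li_k(x),\qquad\gamma_x\in\Q.
\]
A formula of the same form exists for $\Li_k(r)$, for every rational
$r\in[-1,1]$, and for $\pi^{2l}\log r_1\cdots\log r_{k-2l}$, for every $l$
with $0\le2l\le k$ and all positive rationals $r_1,\dots,r_{k-2l}$.
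\end{theorem}

In particular, the $\Q$-span of the values $\Li_k(x)$ at rational points
of $(0,\varepsilon)$ is the same for all $0<\varepsilon\le1$.

\begin{example}
For $k=2$ and $\xi=36[\frac12]-36[\frac14]-12[\frac18]+6[\frac1{64}]$ we get
\[
E_1(\xi)=-36\bigl(v(\tfrac12)-2v(\tfrac34)-v(\tfrac78)
+v(\tfrac{63}{64})\bigr)\otimes v(2)=0
\]
by \eqref{eq:mult}. So \eqref{eq:crit} accounts for the shape of
\eqref{eq:pi2}.
\end{example}

\begin{example}
For $k=3$ and $\xi=36[\frac12]-18[\frac14]-4[\frac18]+[\frac1{64}]$ we again
have $E_1(\xi)=0$. However, $E_2(\xi)=-\pi^2v(2)$ by \eqref{eq:pi2}, which
explains the term $-\pi^2\log2$ in \eqref{eq:z3}.
\end{example}

\begin{remark}
Theorem~\ref{T1} is an existence theorem, and we give no bound for the
number of terms. The arguments are not powers of one base, so the formulas
do not yield a digit-extraction algorithm. We also do not know whether all
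arguments can be taken of the form $1/b$. The exponent $\frac13$ is the
limit of our use of the large sieve.
\end{remark}

\section{Proof of the Theorem}

Let $\Q[\cX]$ and $\R[\cX]$ be the spaces of finite formal sums of elements
of $\cX$ with rational and real coefficients. Everything will follow from
the next theorem.

\begin{theorem}\label{T2}
The $\R$-linear map
\[
(E_1,\dots,E_k):\ \R[\cX]\longrightarrow
\bigl(\R\otimes V\otimes\Sym^{k-1}V\bigr)\oplus
\bigoplus_{w=2}^k\bigl(\R\otimes\Sym^{k-w}V\bigr)
\]
is surjective.
\end{theorem}

We first deduce Theorem~\ref{T1}. Let $N_w\subset\Q[\cX]$ be the common
kernel of $T_1,\dots,T_w$. Thus $N_1$ is the kernel of the $\Q$-linear map
$E_1:\Q[\cX]\to V\otimes\Sym^{k-1}V$. For $w\ge2$, Lemma~\ref{L1} gives a
$\Q$-linear map $J_w:N_{w-1}\to\Sym^{k-w}V$ such that, on $N_{w-1}$,
\[
T_w=\zeta^\mm(w)\otimes J_w\qquad\text{and}\qquad E_w=\zeta(w)J_w .
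\]
The kernel of $J_w$ is $N_w$. Kernels commute with extension of scalars.
Hence, by induction, $\R\otimes N_w$ is the common kernel of
$E_1,\dots,E_w$ in $\R[\cX]$. By Theorem~\ref{T2}, the maps $E_1$ and
$J_2,\dots,J_k$ become surjective over $\R$. They are therefore surjective
over $\Q$.

Now let $A$ be any chain. Choose $\xi\in\Q[\cX]$ with $T_1(\xi)=T_1(A)$.
Suppose that $T_1,\dots,T_{w-1}$ vanish on $A-\xi$. Then
$T_w(A-\xi)\in\zeta^\mm(w)\otimes\Sym^{k-w}V$ by Lemma~\ref{L1}. Since $J_w$
is surjective, we can add an element of $N_{w-1}$ to $\xi$ so that
$T_w(A-\xi)=0$ as well. At $w=k$ we take periods and obtain
\[
\per A_k=\sum_{x\in\cX}\gamma_x\Li_k(x).
\]
The chains $[r]$ give $\Li_k(r)$ for $0<r\le1$, including $\zeta(k)$.
Negative arguments follow from $\Li_k(-r)=2^{1-k}\Li_k(r^2)-\Li_k(r)$. The
chains \eqref{eq:logchain} give $\pi^{2l}(\log r)^{k-2l}$, and general
products follow by polarization. So Theorem~\ref{T1} is reduced to
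Theorem~\ref{T2}.

\medskip\noindent
{\bf Proof of Theorem~\ref{T2}.}
A linear functional that vanishes on the image consists of linear maps
$P_w:\Sym^{k-w}V\to\R$, $2\le w\le k$, and
$\Lambda:V\otimes\Sym^{k-1}V\to\R$ such that
\begin{equation}\label{eq:rel}
\Lambda(1-x;x)=\sum_{w=2}^kP_w(x)\Li_w(x)\qquad\text{for all }x\in\cX.
\end{equation}
Here $P_w(x)$ stands for $P_w(v(x)^{k-w})$, and $\Lambda(r;x)$ for
$\Lambda(v(r)\otimes v(x)^{k-1})$. We have to show that all these maps are
zero. For fixed $x$, the function $\Lambda(\,\cdot\,;x)$ is completely
additive. The task is thus akin to Erd\H os's characterization of the
logarithm among additive functions \cite{Erdos}, and the first thing we
shall do with $\Lambda$ is to subtract a logarithm from it.

Fix a prime $p$ and a positive rational $\rho$ whose denominator is
divisible by $p$. It suffices to prove that
\begin{equation}\label{eq:goal}
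P_w(\rho)=0\quad(2\le w\le k),\qquad\Lambda(p;\rho)=0.
\end{equation}
Indeed, for an arbitrary positive rational $\sigma$, the expressions
$P_w(\sigma p^{-j})$ and $\Lambda(p;\sigma p^{-j})$ are polynomials in $j$.
By \eqref{eq:goal} they vanish for large $j$, and hence for $j=0$. Finally,
the powers $v(\sigma)^d$ span $\Sym^dV$.

\smallskip
{\it Step 1. A supply of fractions.}
Write $\rho=\rho_1/(\rho_2p^u)$, where $u\ge1$ and $\rho_1,\rho_2$ are
positive integers prime to $p$. Choose a prime $q\nmid p\rho_1\rho_2$.
Since $\theta>\frac13$, we can choose a positive integer $N$ such that
\[
m=N+2k+2\quad\text{and}\quad n=3N\quad\text{satisfy}\quad m<\theta n.
\]
Put $L=(k+1)^2$. The letter $C$ denotes positive constants that depend only
on the data chosen so far.

There are three further parameters: an integer $z\ge pq\rho_1\rho_2$, a
number $0<\delta<1$, and a number $y$. We take $z$ large and $\delta$ small
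in terms of the constants $C$, and then $y$ large in terms of everything
else. Let $W$ be the product of the primes up to $z$ other than $p$ and
$q$. Let $\cP_1$ and $\cP_2$ be the sets of primes in $(y,(1+\delta)y]$ and
in $(2y,2(1+\delta)y]$. Give $\Omega=\cP_1^m\times\cP_2^n$ the uniform
probability measure, with expectation $\Ex$ and norm
$\|f\|=(\Ex f^2)^{1/2}$. For $1\le i\le L$ and
$\omega=(t_1,\dots,t_m,s_1,\dots,s_n)\in\Omega$ set
\[
a=W\rho_1^i\rho_2^{L-i}\,t_1\cdots t_m,\qquad
b=p^{ui}s_1\cdots s_n,\qquad c=b-a,\qquad x=\frac ab.
\]
For large $y$ the integers $a$ and $b$ are coprime, and $x\in\cX$ because
$m<\theta n$. Moreover $c$ is prime to $ab$, and in particular to $pW$.
With $x_0=W\rho_2^L2^{-n}y^{m-n}$ we have, for large $y$,
\begin{equation}\label{eq:sizes}
(1+\delta)^{-n}\le\frac x{x_0\rho^i}\le(1+\delta)^m,\qquad
(1+\delta)^{-1}\le\frac c{p^{ui}(2y)^n}\le(1+\delta)^n,
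\end{equation}
and also $x_0\le\delta$ and $x\le\frac12$.

Let $\cF$ be the space spanned by the real functions on $\Omega$ that depend
on at most $k$ of the $m+n$ coordinates. It contains every polynomial of
degree at most $k$ in $v(t_1),\dots,v(s_n)$.

\smallskip
{\it Step 2. Factorizations of $c$.}
Put $Y=y^N/q$, and let $\cE$ be the set of integers in $[Y,qY)$ that are
prime to $pW$. Give $\cE$ the probability measure $\mu(e)=1/(Ze)$, where
$Z=\sum_{e\in\cE}1/e$. By a \emph{factorization} we mean a representation
\[
c=q^he_1e_2e_3,\qquad h\ge1,\quad e_1,e_2,e_3\in\cE .
\]
For $e,e'\in\cE$ there is exactly one integer $h=h(c,e,e')$ such that
$c/(q^hee')$ lies in $[Y,qY)$. Since $q^3Y^3=y^n\le c\le Cy^n$, we have
$1\le h\le h_0$ for some $h_0\le C$. As $c$ is prime to $pW$, a
factorization with $e_1=e$ and $e_2=e'$ exists if and only if $q^hee'$
divides $c$ for this $h$, and then it is unique.

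For fixed $i$ and a function $G(\omega,e_1,e_2,e_3)$ define
\[
\langle G\rangle=Z^{-2}\;\Ex\sum_{c=q^he_1e_2e_3}\varphi(q^h)\,
G(\omega,e_1,e_2,e_3),
\]
where the sum is over all factorizations and $\varphi$ is Euler's function.
This functional is positive, and symmetric in $e_1,e_2,e_3$. Let
$\varepsilon(e,e')=\varepsilon(e',e)$ be the least number such that
\begin{equation}\label{eq:eps}
\bigl|\langle fg\,\one_{e_1=e,\,e_2=e'}\rangle-\mu(e)\mu(e')\,\Ex(fg)\bigr|
\le\varepsilon(e,e')\,\mu(e)\mu(e')\,\|f\|\,\|g\|
\end{equation}
for all $f,g\in\cF$ and all $i$. By Lemma~\ref{L2} below, our choice of
parameters ensures that
\begin{equation}\label{eq:mean}
\sum_{e,e'\in\cE}\mu(e)\mu(e')\,\varepsilon(e,e')\le\kappa^2,
\qquad\text{where }\kappa=\tfrac1{100}.
\end{equation}
In particular,
\begin{equation}\label{eq:upper}
\langle f^2\rangle\le2\|f\|^2\qquad(f\in\cF).
\end{equation}
Call $e$ \emph{good} if $\sum_{e'}\mu(e')\varepsilon(e,e')\le\kappa$, and
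\emph{bad} otherwise. By \eqref{eq:mean}, the bad elements have measure at
most $\kappa$. Note that goodness does not depend on $i$.

Let $F\in\cF$. Let $\lambda:\cE\to\cF$ vanish at the bad elements and satisfy
$\sum_e\mu(e)\lambda(e)=0$. We claim that
$U=F-\lambda(e_1)-\lambda(e_2)-\lambda(e_3)$ satisfies
\begin{equation}\label{eq:key}
\langle U^2\,\one_{e_1,e_2,e_3\text{ good}}\rangle\ge\tfrac12\|F\|^2 .
\end{equation}
Put $D^2=\sum_e\mu(e)\|\lambda(e)\|^2$. Summing \eqref{eq:eps} over $e$ and
$e'$, we find
\begin{align*}
\langle F^2\rangle&\ge(1-\kappa)\|F\|^2,&
|\langle F\lambda(e_1)\rangle|&\le\kappa\|F\|D,\\
\langle\lambda(e_1)^2\rangle&\ge(1-\kappa)D^2,&
|\langle\lambda(e_1)\lambda(e_2)\rangle|&\le\kappa D^2 .
\end{align*}
In the two estimates on the right the main terms vanish because $\lambda$ has
mean zero. In the last one we used
$2\|\lambda(e)\|\|\lambda(e')\|\le\|\lambda(e)\|^2+\|\lambda(e')\|^2$ for good
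$e,e'$. By symmetry it follows that
\[
\langle U^2\rangle\ge(1-4\kappa)\|F\|^2+(3-12\kappa)D^2 .
\]
In the same way,
\[
\langle F^2\one_{e_3\text{ bad}}\rangle\le2\kappa\|F\|^2,\qquad
\langle\lambda(e_1)^2\one_{e_3\text{ bad}}\rangle\le2\kappa D^2 .
\]
If $e_3$ is bad, then $U^2\le3(F^2+\lambda(e_1)^2+\lambda(e_2)^2)$. Hence the
factorizations with at least one bad factor contribute at most
$18\kappa\|F\|^2+36\kappa D^2$ to $\langle U^2\rangle$. What remains is at
least $(1-22\kappa)\|F\|^2+(3-48\kappa)D^2$, which proves \eqref{eq:key}.

\smallskip
{\it Step 3. Substitution into \eqref{eq:rel}.}
Define
\[
P_1(x)=\frac{\Lambda(q;x)}{\log q},\qquad
\Lambda_0(r;x)=\Lambda(r;x)-P_1(x)\log r .
\]
Then $\Lambda_0$ is again given by a linear map $V\otimes\Sym^{k-1}V\to\R$,
and $\Lambda_0(q;x)=0$. Since $1-x=c/b$ and $\Li_1(x)=-\log(1-x)$,
equation \eqref{eq:rel} becomes
\[
\Lambda_0(b;x)+\sum_{w=1}^kP_w(x)\Li_w(x)=\Lambda_0(c;x).
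\]
Let $K(x)$ be the mean of $\Lambda_0(e;x)$ over the good $e$, with weights
proportional to $\mu(e)$. Put $\lambda(e)=\Lambda_0(e;x)-K(x)$ for good $e$,
and $\lambda(e)=0$ for bad $e$. For each $i$ this is a function $\lambda$ of
the kind considered in Step~2. Further, put
\[
Q_0=\Lambda_0(b;x)-3K(x),\qquad Q_j=\sum_{w=1}^kj^{-w}P_w(x)\quad(j\ge1).
\]
For every factorization with good $e_1,e_2,e_3$ we then have
\begin{equation}\label{eq:ident}
\sum_{j\ge0}Q_jx^j=\lambda(e_1)+\lambda(e_2)+\lambda(e_3).
\end{equation}
The matrix $(j^{-w})_{1\le j,w\le k}$ has a nonzero determinant of
Vandermonde type. So $P_1(x),\dots,P_k(x)$ are fixed linear combinations of
$Q_1,\dots,Q_k$, and
\begin{equation}\label{eq:tail}
|Q_j|\le C\,(|Q_1|+\dots+|Q_k|)\qquad\text{for all }j\ge1.
\end{equation}
The dependence on $i$ is polynomial, because
\begin{align*}
v(x)&=i\,v(\rho)+v(W\rho_2^L)+v(t_1\cdots t_m)-v(s_1\cdots s_n),\\
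v(b)&=i\,u\,v(p)+v(s_1\cdots s_n).
\end{align*}
Thus $Q_j=\sum_{d=0}^kQ_{j,d}\,i^d$, with coefficients $Q_{j,d}\in\cF$ that do
not depend on $i$.

\smallskip
{\it Step 4. Comparison of coefficients.}
Set
\[
F_i=\sum_{j=0}^k\sum_{d=0}^k i^d\rho^{ij}\,x_0^jQ_{j,d}\in\cF,\qquad
H^2=\sum_{j=0}^k\sum_{d=0}^kx_0^{2j}\|Q_{j,d}\|^2 .
\]
The left-hand side of \eqref{eq:ident} equals $F_i+R_i$, where
\[
R_i=\sum_{j=1}^kQ_j\bigl(x^j-(x_0\rho^i)^j\bigr)+\sum_{j>k}Q_jx^j .
\]
We bound the first sum by \eqref{eq:sizes}. For the second we use
\eqref{eq:tail}, $x\le\min(\frac12,Cx_0)$, and $x_0^{k+1}\le\delta x_0^j$ for
$j\le k$. This gives the pointwise estimate
\[
|R_i|\le C\delta\sum_{j=1}^k\sum_{d=0}^kx_0^j|Q_{j,d}| .
\]
Apply \eqref{eq:key} with $F=F_i$. By \eqref{eq:ident}, $U=-R_i$ on the
factorizations with good factors. Using \eqref{eq:upper}, we get
\[
\tfrac12\|F_i\|^2\le\langle R_i^2\rangle\le C\delta^2H^2,\qquad 1\le i\le L.
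\]

On the other hand, $\rho$ is positive and different from $1$. So the $L$
sequences $i\mapsto i^d\rho^{ij}$, $0\le j,d\le k$, form a basis of the
solutions of a linear recurrence of order $L$ with nonzero characteristic
roots. The $L\times L$ matrix of their values at $i=1,\dots,L$ is therefore
invertible, and $H^2\le C\sum_i\|F_i\|^2$. Altogether
$H^2\le C\delta^2H^2$. As $\delta$ is small, this forces $H=0$.

Hence $Q_0,\dots,Q_k$ vanish identically as polynomials in $i$, and so do
$P_1(x),\dots,P_k(x)$. The coefficient of $i^{k-w}$ in $P_w(x)$ is
$P_w(\rho)$, so $P_w(\rho)=0$ for $1\le w\le k$. The coefficient of $i^k$ in
$Q_0$ is $u\Lambda_0(p;\rho)$, so $\Lambda_0(p;\rho)=0$. Finally,
$\Lambda(p;\rho)=\Lambda_0(p;\rho)+P_1(\rho)\log p=0$. This is
\eqref{eq:goal}.\qed

\medskip
It remains to justify \eqref{eq:mean}. The point of using three factors
$e_1,e_2,e_3$ is that prescribing two of them imposes only a congruence on
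$a$ and $b$, and its modulus is within reach of the large sieve.

\begin{lemma}\label{L2}
For fixed $z$ and $\delta$,
\[
\limsup_{y\to\infty}\sum_{e,e'\in\cE}\mu(e)\mu(e')\,\varepsilon(e,e')
\le C\Bigl(\frac1z+\delta\Bigr).
\]
\end{lemma}

\begin{proof}
In this proof, constants implied by $\ll$ and $O$ may depend on $z$ and
$\delta$. Put $\nu=2N+1$, so that $m+n-2k=2\nu$. For a Dirichlet character
$\chi$, let $\tau_1(\chi)$ and $\tau_2(\chi)$ be its mean values on $\cP_1$
and $\cP_2$. For a positive integer $r$, let $\iota(r)=1$ if $r$ has a prime
factor in $\cP_1\cup\cP_2$, and $\iota(r)=0$ otherwise. Define
\[
\eta(r)=\iota(r)+\sum_{\substack{\chi\bmod r\\ \chi\ne\chi_0}}
\bigl(|\tau_1(\chi)|^{2\nu}+|\tau_2(\chi)|^{2\nu}\bigr),
\]
where $\chi_0$ is the principal character.

\smallskip
{\it Step 1. A single congruence.}
We show that, for $r$ prime to $pW$ and $f,g\in\cF$,
\begin{equation}\label{eq:cong}
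\bigl|\varphi(r)\,\Ex(fg\,\one_{r\mid c})-\Ex(fg)\bigr|
\le C\eta(r)\|f\|\|g\| .
\end{equation}
Since $a$ and $b$ are coprime,
$\varphi(r)\one_{r\mid c}=\sum_{\chi\bmod r}\chi(a)\overline{\chi(b)}$. The
principal character contributes $\Ex(fg)$, with an error of at most
$\iota(r)\|f\|\|g\|$.

For the other characters we use Hoeffding's decomposition \cite{Hoeffding}.
It writes $f$ as an orthogonal sum $\sum_If_I$, where $I$ runs over the sets
of at most $k$ coordinates and $f_I$ depends only on the coordinates in $I$.
In particular $\sum_I\|f_I\|\le C\|f\|$. Decompose $g$ in the same way. At
least $2\nu$ coordinates lie outside $I\cup I'$, and averaging over them
first gives
\[
\bigl|\Ex\bigl(f_Ig_{I'}\chi(a)\overline{\chi(b)}\bigr)\bigr|
\le\max\bigl(|\tau_1(\chi)|,|\tau_2(\chi)|\bigr)^{2\nu}\|f_I\|\|g_{I'}\| .
\]
Summation over $I$, $I'$ and $\chi$ yields \eqref{eq:cong}.

\smallskip
{\it Step 2. The mean value of $\eta$.}
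As $y\to\infty$, the number $Z$ tends to a positive limit. For $d$ prime to
$pW$, the $\mu$-measure of the multiples of $d$ is $\ll1/d$, uniformly in
$d$, and it tends to $1/d$ when $d$ is fixed. We claim that
\begin{equation}\label{eq:eta}
\sum_{e,e'\in\cE}\mu(e)\mu(e')\,\eta(q^hee')\ll\frac1{\log y},
\qquad1\le h\le h_0 .
\end{equation}
The term $\iota$ contributes $\ll\sum_{\ell\in\cP_1\cup\cP_2}1/\ell\ll1/\log y$.

The character sums are treated as in the proof of the
Barban--Davenport--Halberstam theorem (cf.\ \cite[Ch.~17]{IK}). Let $\tau$
be $\tau_1$ or $\tau_2$, let $X=q^{h_0}y^{2N}$, and let $d(r)$ be the number
of divisors of $r$. Since $\mu(e)\mu(e')\ll1/(q^hee')$, it suffices to bound
\[
\Sigma=\sum_{r\le X}\frac{d(r)}r
\sum_{\substack{\chi\bmod r\\ \chi\ne\chi_0}}|\tau(\chi)|^{2\nu}.
\]
Each $r\le X$ has $O(1)$ prime factors in $\cP_1\cup\cP_2$, and
$|\cP_1|,|\cP_2|\gg y/\log y$. So replacing $\chi$ by the primitive
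character inducing it changes $\tau(\chi)$ by $O((\log y)/y)$. Grouping the
characters by their conductors, we obtain
\begin{equation}\label{eq:Sigma}
\Sigma\ll X\log X\Bigl(\frac{\log y}y\Bigr)^{2\nu}
+(\log y)^2\sum_{1<r\le X}\frac{d(r)}r
\sideset{}{^*}\sum_{\chi\bmod r}|\tau(\chi)|^{2\nu},
\end{equation}
where the star restricts the sum to primitive characters. The first term is
$\ll1/y$.

Let $B=2\nu+6$. By the Siegel--Walfisz theorem \cite[Sec.~5.9]{IK}, for
primitive $\chi$ of conductor $1<r\le(\log y)^B$ the mean $\tau(\chi)$ is
smaller than any fixed negative power of $\log y$. These conductors
therefore contribute $\ll1/\log y$.

For larger conductors write $\tau(\chi)^\nu=\sum_{l\le(4y)^\nu}a_l\chi(l)$.
Here $\sum a_l=1$ and $0\le a_l\ll((\log y)/y)^\nu$, so that
$\sum a_l^2\ll((\log y)/y)^\nu$. The large sieve inequality
\[
\sum_{r\le S}\ \sideset{}{^*}\sum_{\chi\bmod r}
\Bigl|\sum_{l\le T}a_l\chi(l)\Bigr|^2\le(S^2+T)\sum_{l\le T}|a_l|^2
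\]
(see \cite[Theorem~7.13]{IK}) and the bound $d(r)\ll r^{1/(4N)}$ show that,
for $S\le X$, the range $S<r\le2S$ contributes to \eqref{eq:Sigma} an amount
\[
\ll(\log y)^{\nu+2}\bigl(S^{1+1/(4N)}y^{-\nu}+S^{-1/2}\bigr).
\]
We have $X^{1+1/(4N)}\ll y^{\nu-1/2}$. Summing over dyadic
$S\ge(\log y)^B$ therefore gives
$\ll(\log y)^{\nu+2}\bigl(y^{-1/2}+(\log y)^{-\nu-3}\bigr)\ll1/\log y$. This
proves \eqref{eq:eta}.

\smallskip
{\it Step 3. The mean value of $\varepsilon$.}
Let $\psi(r)=\prod(1-1/\ell)^{-1}$, the product being over the primes
$\ell\ne q$ that divide $r$. For $h\ge1$ we have
\begin{equation}\label{eq:psi}
\frac{\varphi(q^h)}{Z^2\varphi(q^hee')}=\mu(e)\mu(e')\,\psi(ee').
\end{equation}
Call the pair $(e,e')$ \emph{regular} if, for each $i$, the exponent
$h(c,e,e')$ is constant on $\Omega$. For a regular pair,
\[
\langle fg\,\one_{e_1=e,\,e_2=e'}\rangle
=Z^{-2}\varphi(q^h)\,\Ex\bigl(fg\,\one_{q^hee'\mid c}\bigr),
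\]
and we evaluate this by \eqref{eq:cong} and \eqref{eq:psi}. For any pair,
the absolute value of the left-hand side is at most
\[
Z^{-2}\sum_{h=1}^{h_0}\varphi(q^h)\,
\Ex\bigl(|fg|\,\one_{q^hee'\mid c}\bigr).
\]
We estimate this by the Cauchy--Schwarz inequality, applying \eqref{eq:cong}
to $f^2$ and to $g^2$. The two cases combine to give
\[
\varepsilon(e,e')\le C\bigl(\psi(ee')-1\bigr)+C\,\one_{(e,e')\text{ irregular}}
+C\psi(ee')\sum_{h=1}^{h_0}\eta(q^hee').
\]

Since $\psi(ee')\ll\log\log y$, the mean of the third term tends to $0$ by
\eqref{eq:eta}.

For the first term, all prime factors of $e\in\cE$ other than $q$ exceed $z$.
Thus $\psi(e)=\sum1/\varphi(d)$, summed over the squarefree divisors $d$ of
$e$ that are composed of primes greater than $z$. By dominated convergence,
the mean of $\psi(e)$ tends to
\[
\prod_{\ell>z}\Bigl(1+\frac1{\ell(\ell-1)}\Bigr)\le\exp(1/z),
\]
the product being over primes. As $\psi(ee')\le\psi(e)\psi(e')$, the mean of
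the first term is at most $C/z+o(1)$.

Finally, if $(e,e')$ is irregular, then by \eqref{eq:sizes} the number
$\log_q(ee')$ lies, modulo $1$, in one of $L$ intervals of length
$(n+1)\log_q(1+\delta)$. These intervals do not depend on $e$ or $e'$. Under
$\mu$, the distribution of $\log_q(e/Y)$ tends to the uniform distribution
on $[0,1)$. So the irregular pairs have measure at most $C\delta+o(1)$, and
the lemma follows.
\end{proof}

\end{document}
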